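\documentclass[a4paper,11pt,leqno]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\addtocounter{section}{-1}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\sU}{\mathsf U}
\newcommand{\sA}{\mathsf A}
\newcommand{\e}{\mathsf e}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\tom}{\widetilde\omega}

\title{\large\textbf{SHARPNESS OF LEVEL SET PERCOLATION FOR THE OCCUPATION TIMES
OF RANDOM INTERLACEMENTS}}
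\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L_{x,u}$ be the time spent at $x\in\Z^d$, $d\ge3$, by continuous-time random
interlacements at level $u$. We prove that the percolation phase transitions of
$\{L_{\cdot,u}>\alpha\}$ and $\{L_{\cdot,u}\le\alpha\}$ are sharp, in $u$ for every
fixed $\alpha$ and in $\alpha$ for every fixed $u$: connection probabilities have
stretched exponential decay in the whole subcritical phase. This answers a question
of Rodriguez. For $\alpha=0$, the argument gives a short proof of the equality
$u_*=u_{**}$ of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira.
\end{abstract}

\section{Introduction}

This article concerns the level sets of the occupation times $(L_{x,u})_{x\in\Z^d}$
of continuous-time random interlacements on $\Z^d$, $d\ge3$. Rodriguez \cite{R}
showed that these sets have non-trivial percolation phase transitions, and that
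connection probabilities decay rapidly far enough inside the subcritical phases. He
asked whether this decay persists up to the critical lines. We show that it does.

\medskip
Let us state the results; the model is recalled in Section \ref{S:not}. For
$u,\alpha\ge0$, let
\begin{equation}\label{sets}
\I^{u,\alpha}=\{x\in\Z^d;\ L_{x,u}>\alpha\},\qquad
\V^{u,\alpha}=\Z^d\setminus\I^{u,\alpha},
\end{equation}
and define
\[
\alpha_*(u)=\inf\{\alpha\ge0;\ \I^{u,\alpha}\text{ does not percolate}\},\qquad
u_*(\alpha)=\inf\{u\ge0;\ \V^{u,\alpha}\text{ does not percolate}\}.
\]
Write $B_R$ and $S_R$ for the $\ell^\infty$-ball and sphere of radius $R$ around
$0$. The parameters $\alpha_{**}(u)$ and $u_{**}(\alpha)$ are defined in the same
way, with absence of percolation replaced by stretched exponential decay of the
probability that the set connects $B_R$ to $S_{2R}$. It is proved in \cite{R} that
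$0<\alpha_*(u)\le\alpha_{**}(u)<\infty$ for $u>0$ and
$0<u_*(\alpha)\le u_{**}(\alpha)<\infty$. Equality is left open there, see Figure 1
and Remark 5.4. Our main result is that, for all $d\ge3$,
\begin{equation}\label{main}
\alpha_*(u)=\alpha_{**}(u)\ \text{ for all }u\ge0,\qquad
u_*(\alpha)=u_{**}(\alpha)\ \text{ for all }\alpha\ge0.
\end{equation}
In fact we treat both sets in both directions. Let $(\cO^v)_{v\in\mathbb R}$ be one
of the four increasing families
\begin{equation}\label{fam}
\I^{e^v,\alpha},\quad \V^{e^{-v},\alpha}\quad(\alpha\ge0\text{ fixed}),\qquad
\I^{u,e^{-v}},\quad \V^{u,e^{v}}\quad(u>0\text{ fixed}).
\end{equation}
Let $\P_v$ be the law of $\cO^v$ and $v_*=\inf\{v;\ \P_v[0\lr\infty]>0\}$. We show
in Theorem \ref{T} that, for some $\rho=\rho(d)>0$ and every $v<v_*$, there is
$c<\infty$ with
\begin{equation}\label{decay}
\P_v[B_R\lr S_{2R}]\le c\,e^{-R^\rho},\quad\text{for all }R\ge1.
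\end{equation}

The set $\V^{u,0}$ is the vacant set of \cite{S}. The equality $u_*(0)=u_{**}(0)$
was proved by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira in the three
articles \cite{RI1,RI2,RI3}, which also describe the supercritical phase. To our
knowledge, no other non-trivial case of \eqref{main} was known. The analogous
equality for the Gaussian free field is due to \cite{DGRS}, and was extended to
other Gaussian fields in \cite{M}. We use none of these results.

\medskip
The plan of the proof is taken from \cite{DGRS,RI1}. One replaces the trajectories
by walks of typical length $T$, interpolates in $T$, and treats separately the case
in which disconnecting a box is very unlikely. Our finite-range model is a
truncation of the finitary interlacements of \cite{Bo}. Three ingredients carry out
this plan.

The first is a differential inequality showing that a change of $T$ has less effect
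than a small change of $u$ (Proposition \ref{P:T}). It takes the place of the
couplings of \cite{RI3}. Its proof rests on the fact that one additional, suitably
randomized path can be hidden among the paths already present.

The second bounds the probability that a whole box is pivotal by the derivative in
$u$, with only a polynomial loss (Lemma \ref{L:piv}). We glue connections with the
FKG inequality, in the spirit of \cite{C}, to bound a conditional variance from
below, and then apply the Poincar\'e inequality. No finite energy is needed.

These two ingredients give sharpness in $u$. This yields the first equality in
\eqref{main} only where $\alpha_*$ is continuous. To obtain it for every $u$, we
compare the derivatives in $u$ and $\alpha$, as in \cite{AG}. Local surgery loses
far too much here, since an additional trajectory is a long object. We cover it by
a chain of shorter loops and hide all loops but one by reconnecting the other
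trajectories. Iterating this reduces the loss to a small power of $T$ (Proposition
\ref{P:A}).

\medskip
The article is organized as follows. Section \ref{S:not} introduces the
finite-range model and two auxiliary lemmas. The two differential inequalities are
proved in Sections \ref{S:T} and \ref{S:A}. Section \ref{S:piv} deals with pivotal
boxes, and Section \ref{S:fs} contains a finite-size criterion for percolation. The
proof of \eqref{main} and \eqref{decay} is completed in Section \ref{S:end}.

\medskip
Constants $c,c'$ are positive and may change from line to line. They may depend on
$d$, on the family in \eqref{fam}, and on a fixed compact interval containing $v$.
The constants $C,C_1,\dots$ and the exponent $\rho>0$ depend on $d$ only. A quantity
bounded by $c\exp(-T^\rho)$ is called \emph{negligible} and denoted by $\e_T$. The
parameter $T$ is always large.

\section{Notation and useful results}\label{S:not}

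We write $B(x,r)$ and $S(x,r)$ for $\ell^\infty$-balls and spheres, $g$ for the
Green function of simple random walk, and $p_n(x)$ for its $n$-step transition
probability from $0$ to $x$. Recall that $g(x,y)\le c(1+|x-y|)^{2-d}$ and
\begin{equation}\label{heat}
p_n(x)\le cn^{-d/2},\qquad p_n(x)\ge c'n^{-d/2}\ \text{ if $|x|_\infty\le2\sqrt n$,
$x$ has the parity of $n$, and $n\ge c$.}
\end{equation}
The interlacement trajectories at level $u$ which hit a finite set $K$, seen from
their entrance in $K$, form a Poisson process with intensity
$u\sum_{x\in K}e_K(x)P_x$. Here $P_x$ is the law of the walk from $x$, and $e_K(x)$
is its probability never to return to $K$. Each visit carries an independent
exponential holding time of mean one, and $L_{x,u}$ is the sum of those at $x$.

A \emph{path} is a finite nearest-neighbor sequence $w=(w(0),\dots,w(n-1))$, and
$|w|=n$. For real $T$, let $\kappa=1/T$, $q=(1-\kappa)/2d$, and
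\[
\nu(w)=\kappa^2q^{|w|-1},\qquad \nu_T(w)=\nu(w)\cdot\big(1\wedge(T^2-|w|)_+\big).
\]
A \emph{killed walk} is a simple random walk with $N$ sites, where
$P[N=n]=\kappa(1-\kappa)^{n-1}$, $n\ge1$. Give each pair $(w,j)$ with $w(j)=x$ the
weight $\nu(w)$. This defines a probability, under which
\begin{equation}\label{palm}
\text{the past and the future of $w$ at time $j$ are independent killed walks from $x$.}
\end{equation}
Let $\omega$ be a Poisson process of paths with intensity $u\nu_T$, equipped with
holding times. We define the sets \eqref{sets} and \eqref{fam} from $\omega$, and
write $\P_{v,T}$, or just $\P$, for the resulting law. It is invariant under lattice
symmetries, and sets at distance at least $T^2$ are independent. By \eqref{palm},
the $\nu$-paths hitting $K$, seen from their entrance, are killed walks from
$x\in K$, weighted by the probability that a killed walk does not return to $K$.
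Hence $\P_{v,T}[A]\to\P_v[A]$ as $T\to\infty$, for every local event $A$.

Let $\ell_x$ be the number of visits of $\omega$ to $x$. We identify paths with
their visit counts, so that $\omega+w$ makes sense. Given $\ell$, the events
$\{x\in\I^{u,\alpha}\}$ are independent, with probabilities
$P[\mathrm{Poi}(\alpha)<\ell_x]$. Throughout, $f$ is an increasing $\{0,1\}$-valued
local function of $\I^{u,\alpha}$, and no constant depends on $f$. Set
\[
F(\ell)=\E[f\,|\,\ell],\qquad D_wF(\ell)=F(\ell+w)-F(\ell),\qquad
\nabla_yF(\ell)=\big(F(\ell)-F(\ell-\delta_y)\big)1\{\ell_y\ge1\}.
\]
Then
\begin{equation}\label{nabla}
\nabla_yF(\ell)=P[\mathrm{Poi}(\alpha)=\ell_y-1]\cdot\P[y\text{ is pivotal}\,|\,\ell],
\end{equation}
and the last factor does not depend on $\ell_y$. We use the Mecke and Russo formulas
and the FKG and Poincar\'e inequalities for Poisson processes, see \cite{LP},
Chapters 4 and 18--20. Russo's formula gives (with $\alpha>0$ for the second
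identity)
\[
\sU:=u\,\partial_u\E f=u\sum_w\nu_T(w)\E[D_wF],\qquad
\sA:=-\partial_\alpha\E f=\sum_y\E[\nabla_yF].
\]
Since $f$ is increasing and $\{0,1\}$-valued, the Poincar\'e inequality reads as
follows. If $\cF$ is generated by the paths outside a set $W$ of paths and their
holding times, then
\begin{equation}\label{poinc}
\E[\mathrm{Var}(f\,|\,\cF)]\le u\sum_{w\in W}\nu_T(w)\E[D_wF].
\end{equation}

The next lemma says when additional points can be hidden in a Poisson process. The
moment bound in its proof is that of \cite{JOR}.

\begin{lemma}\label{L:hide}
Let $\xi$ be the sum of independent Poisson processes $\xi_1,\dots,\xi_k$ with the
same finite intensity $\varrho$ on a countable set. Let $\phi\ge0$ satisfy
$M=\int\phi\,d\varrho^{\otimes k}\le M_0$. Assume that freezing any non-empty set of
variables of $\phi$ and integrating the others gives at most $\delta$. Then, for
small $\delta$ and $0\le G\le1$,
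\begin{equation}\label{hide}
\int\phi(w)\,E[G(\xi+w_1+\dots+w_k)]\,d\varrho^{\otimes k}
\le(M+\delta^{1/4k})E[G(\xi)]+ce^{-c'\delta^{-1/4k}},
\end{equation}
with $c,c'$ depending on $k,M_0$. If $k=1$, then
$\sum_{w\in\xi}\phi(w)\ge M-\delta^{1/4}$ outside an event of probability
$e^{-c'\delta^{-1/2}}$, and the left side of \eqref{hide} is at least
$(M-\delta^{1/4})E[G(\xi)]-ce^{-c'\delta^{-1/2}}$.
\end{lemma}

\begin{proof}
By Mecke's formula the left side is $E[\Phi\,G(\xi)]$, where $\Phi$ is the sum of
$\phi$ over $\xi_1\times\dots\times\xi_k$. Expand $\Phi^p$ as a sum over $p$ tuples.
Each entry of the $j$-th tuple is a new point or repeats one of at most $j-1$
earlier points. Integrating the new points, starting with the last tuple, gives
$E[\Phi^p]\le(M+p^k\delta)^p$. With $t=\delta^{1/4k}$ and $p=[t^{-2}]$,
\[
E[\Phi;\ \Phi>M+t]\le(M+t)\Big(\frac{M+t^2}{M+t}\Big)^p\le ce^{-c'/t},
\]
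and \eqref{hide} follows. For $k=1$, the Laplace transform gives
$P[\Phi<M-t]\le\exp(-t^2/2\delta M)$.
\end{proof}

Let $\varepsilon=\varepsilon(d)>0$ be small; it is chosen after all other exponents.
Let $\lambda$ be the power of two in $[T^\varepsilon,2T^\varepsilon)$. A path $w$ is
\emph{regular} if $|w(i)-w(j)|_\infty\le\lambda|i-j|^{1/2}$ for all $i,j$, and $w$
visits each box $B(y,r)$, $r\in\mathbb N_*$, at most $\lambda r^2$ times. Two paths
$w,w'$ are \emph{transversal} if, for each such box, at most $\lambda^3r$ pairs
$(i,j)$ satisfy $w(i)=w'(j)\in B(y,r)$.

\begin{lemma}\label{L:reg}
Outside an event of negligible probability, a simple random walk with at most $T^2$
sites is regular, and transversal to a given regular path with at most $T^2$ sites.
\end{lemma}

\begin{proof}
The displacement bound follows from Azuma's inequality. If $m\ge0$ and
$\sum_zg(y,z)m(z)\le b$ for all $y$, the Markov property bounds the $k$-th moment of
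$\sum_im(X_i)$ by $k!\,b^k$. This sum thus exceeds $sb$ with probability at most
$2e^{-s/2}$. For the indicator of $B(y,r)$ one can take $b=cr^2$. For the visit
counts of a regular path in $B(y,r)$ one can take $b=c\lambda r$, by summing over
dyadic annuli. Only polynomially many boxes need to be considered.
\end{proof}

The lemma extends to any measure on tuples of such paths which is bounded by a
polynomial in $T$ times the law of independent walks, summed over polynomially many
starting points and lengths.

We finally explain how errors are recorded. Let $\Piv(x)$ be the event that the
value of $f$ can be changed by modifying $\I^{u,\alpha}$ inside $B(x,T^3)$. Set
\[
\Pi=\sum_x\P[\Piv(x)],\qquad\text{and write $A\preceq B$ if $A\le B+\e_T\Pi$.}
\]
Our test functions $H$ will have the form $D_\gamma F(\cdot+\gamma')$ or
$\nabla_yF(\cdot+\gamma')$, with $\gamma,\gamma',y$ inside $B(x,T^2)$. They satisfy
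$0\le H(\ell)\le\P[\Piv(x)|\ell]$, and the right side only depends on $\ell$ outside
$B(x,T^3)$. The paths of $\omega$ which meet $B(x,T^2)$ stay in $B(x,T^3)$. Up to a
negligible probability, they coincide with a Poisson process $\tom$ of intensity
$u\nu$ on the paths meeting $B(x,T^2)$. Conditioning on the other paths and dividing
$H$ by the conditional probability of $\Piv(x)$, we see that
\begin{equation}\label{loc}
\begin{split}
&\text{a linear inequality valid up to $\e_T$ for $\tom$ and all $[0,1]$-valued functions}\\
&\text{$G$ of the visit counts is valid up to $\e_T\,\P[\Piv(x)]$ for $\omega$ and $H$.}
\end{split}
\end{equation}
For the same reason, it costs $\e_T\P[\Piv(x)]$ to discard an event of negligible
probability that only involves added paths and paths meeting $B(x,T^2)$. In this way
we always discard added walks with more than $T^{3/2}$ sites.

\section{Changing the length of the trajectories}\label{S:T}

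The function $T\mapsto\E f$ is locally Lipschitz, and smooth when
$T^2\notin\mathbb N$. We show that it varies slowly.

\begin{proposition}\label{P:T}
$|T\partial_T\E f|\preceq T^{-1/20}\,\sU$.
\end{proposition}

\begin{proof}
For $n\le T^2$, let $\psi(n)=\sum_x\E[D_XF]$, where $X$ is an independent walk from
$x$ with $n$ sites. Set $\psi(n)=0$ for $n>T^2$, so that $\psi\le\Pi$. Let $N,N'$ be
independent lengths of killed walks. Since
\[
\partial_\kappa\big(\kappa^2(1-\kappa)^{n-1}\big)=2P[N=n]-P[N+N'=n],
\]
Russo's formula gives, up to errors $\e_T\Pi$ caused by the truncation,
\begin{equation}\label{russo}
\sU=u\kappa\,E\psi(N),\qquad
T\partial_T\E f=u\kappa\big(E\psi(N+N')-2E\psi(N)\big).
\end{equation}
We show that $E\psi(N+N')$ and $2E\psi(N)$ agree up to a factor $1+O(T^{-1/12})$ and
an error $\e_T\Pi$. Let $h=[T^{9/10}]$, so that $\kappa h\le T^{-1/10}$.

For the lower bound, lack of memory gives
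$E\psi(N+N')\ge(1-\kappa)^hE\psi(N+h+N')$. Erase the $h$ middle sites of a walk with
$N+h+N'$ sites. This leaves a killed walk $Y'$ from some $x$ and, after time
reversal, an independent killed walk $Y$ whose starting point has law
$p_{h+1}(\cdot-x)$. Hence
\begin{equation}\label{split}
\sum_x\E[D_YF(\omega)]+\sum_x\E[D_{Y'}F(\omega+Y)]\preceq E\psi(N+h+N').
\end{equation}
The first sum is $E\psi(N)$. The law of $Y$ has density
$p_{h+1}(w(0)-x)/u\kappa\le cTh^{-3/2}\le T^{-1/3}$ with respect to $u\nu$. By Lemma
\ref{L:hide} with $k=1$ and \eqref{loc}, the second sum is at least
$(1-T^{-1/12})E\psi(N')-\e_T\Pi$.

For the upper bound we use an overlap instead of a gap. Let $Y'$ be a walk from $x$
with $N'+h$ sites. Let $U,V$ be independent and uniform on $\{0,\dots,h-1\}$, and
let $Y$ be an independent walk with $N+h$ sites, translated so that $Y(U)=Y'(V)$.
The sequence $Y(U+N),\dots,Y(U+1),Y'(V),\dots,Y'(V+N'-1)$ is a simple random walk
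with $N+N'$ sites. Therefore $E\psi(N+N')$ is at most the left side of
\eqref{split}, for these $Y,Y'$, plus $\e_T\Pi$. The first sum is now
$E\psi(N+h)\le(1-\kappa)^{-h}E\psi(N)$. Given $Y'$, the density of $Y$ with respect
to $u\nu$ is
\[
\frac{(1-\kappa)^{-h}}{u\kappa h^2}\ \#\{0\le i,j<h;\ w(i)=Y'(j)\}\ 1\{|w|>h\}.
\]
By Lemma \ref{L:reg} we may assume that $Y'$ is regular and $Y$ is transversal to
it. The density is then at most $c\lambda^4Th^{-3/2}\le T^{-1/3}$. By Lemma
\ref{L:hide} and \eqref{loc}, the second sum is at most
$(1+T^{-1/12})E\psi(N'+h)+\e_T\Pi$. The claim follows.
\end{proof}

\section{Comparing the derivatives in $u$ and $\alpha$}\label{S:A}

This section is only needed for the last two families in \eqref{fam}. We assume
$\alpha>0$ and prove

\begin{proposition}\label{P:A}
$\sU\preceq T^{1/50}\,\sA$.
\end{proposition}

A \emph{loop} with $n$ steps is a nearest-neighbor sequence indexed by $\Z/n\Z$; it
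makes $n$ visits. For even $n\le T^2$, let
\[
\beta(n)=\sum_x\E[D_\gamma F],\quad\text{with $\gamma$ an independent random walk
bridge of $n$ steps from $x$ to $x$.}
\]
We first bound $\beta(n)$ with a polynomial loss in $n$, and then reduce long loops
to short ones. The exponent $\eta=\eta(d)>0$ is chosen at the end of the section,
and $\varepsilon$ is small in terms of $\eta$.

\begin{lemma}\label{L:short}
For even $n\in[T^\eta,T]$, one has $\beta(n)\preceq\lambda n^C\sA$, with $C$
independent of $\eta$ and $\varepsilon$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is regular. It has at most $c\lambda^4\sqrt n$
intersections with a transversal path, while the number of intersections has
$u\nu$-integral $un$ by \eqref{palm}. Thus $\tom$ misses $\gamma$ with probability
at most $\exp(-c\sqrt n/\lambda^4)=\e_T$. We may therefore insert the factor
$\sum_j\ell_{\gamma(j)}$ in the definition of $\beta(n)$. Rooting the loop at time
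$j$ and using Mecke's formula,
\begin{equation}\label{insert}
\beta(n)\preceq n\sum_x\E[\ell_xD_\gamma F]
\preceq un\sum_x\E\big[F(\omega+w[\gamma])-F(\omega+w)\big].
\end{equation}
Here $w$ consists of two killed walks from $x$, as in \eqref{palm}, and $w[\gamma]$
is $w$ with $\gamma$ inserted at their junction.

We now grow $\gamma$ by local moves. For a bridge with $2j$ steps, the numbers
$j_1,\dots,j_d$ of positive steps along the axes have law proportional to
$\prod_i(j_i!)^{-2}$ on $\{\sum_ij_i=j\}$. Given these numbers, the steps are in
uniform order. By Efron's theorem \cite{E}, a vector of independent log-concave
variables conditioned on its sum is stochastically increasing in the sum. Hence the
bridge with $2j+2$ steps can be obtained from the one with $2j$ steps by inserting
two opposite steps. We insert them next to each other, and then move one of them by
transposing adjacent steps. Padding with idle moves, we obtain loops
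$\gamma^0=\emptyset,\gamma^1,\dots,\gamma^r=\gamma$ rooted at $x$, with $r\le n^2$
and with deterministic numbers $s_i$ of steps. For $i\ge1$, the loop $\gamma^i$ is a
bridge with two steps inserted, so it takes any given value with probability at most
$n^C(2d)^{-s_i}$.

Let $\ell^i=\omega+w[\gamma^i]$. A transposition moves one visit. An insertion adds
a visit to an already visited site and a visit to one of its neighbors. By
\eqref{nabla}, $\nabla_yF(\ell+\delta_y)\le\alpha\nabla_yF(\ell)$ if $\ell_y\ge1$.
In both cases,
\[
F(\ell^{i+1})-F(\ell^i)\le\sum_{y\in B(x,n)}
\big(\nabla_yF(\ell^{i+1})+\alpha\nabla_yF(\ell^i)\big).
\]
As $n\le T$, the density of $w[\gamma^i]$ with respect to $u\nu$ is at most $n^C$
times the number of visits to $x$. Mecke's formula yields
\[
\E[\nabla_yF(\ell^i)]\le n^C\,\E[\ell_x\nabla_yF]
\le n^C\lambda\,\E[\nabla_yF]+\e_T\P[\Piv(x)],
\]
since $\ell_x$ has an exponential moment, uniformly in $T$. Summing over $i,y,x$ and
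using \eqref{insert} proves the lemma.
\end{proof}

Let $m\ge T^\eta$ be a power of two such that $m'=\lambda^2m\le T$. We define a
measure $\sigma$ on loops with $m'$ steps. The point $\gamma(0)$ is distributed
according to counting measure, $\gamma[-m,m]$ is a two-sided simple random walk, and
the other $m'-2m$ steps form a bridge. We condition the shape on $\gamma[-m,m'-m]$
being regular. By \eqref{heat} and Lemma \ref{L:reg}, this condition has probability
$1-\e_T$, and
\begin{equation}\label{sigma}
\sigma(\gamma)\le c\,(m')^{d/2}(2d)^{-m'}.
\end{equation}
Loops are chained by the kernel
\[
J(\gamma,\gamma')=\frac2m\sum_{m/4\le V<3m/4}1\{\gamma(V)=\gamma'(V-m)\},\qquad
\sum_{\gamma'}J(\gamma,\gamma')\sigma(\gamma')
=\sum_\gamma\sigma(\gamma)J(\gamma,\gamma')=1.
\]
The next lemma hides one link of such a chain. Let $\zeta=1/(25d)$.

\begin{lemma}\label{L:loop}
Let $\pi,\pi'\subset B(x,T^2/2)$ be loops in the support of $\sigma$, and let
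$\mu(\gamma)=m^{d/2}J(\pi,\gamma)\sigma(\gamma)J(\gamma,\pi')$, with total mass
$|\mu|$. For every $[0,1]$-valued function $G$ of the visit counts,
\[
\sum_\gamma\mu(\gamma)\,E[G(\tom+\gamma)]\le(|\mu|+m^{-\zeta})\,E[G(\tom)]+\e_T.
\]
\end{lemma}

\begin{proof}
By \eqref{heat}, $|\mu|\le c$. Let $k=2d$, and split $\tom$ into independent
processes $\omega_1,\dots,\omega_k$ of intensity $\varrho=(u/k)\nu$. Choose integer
intervals $W_1<\dots<W_d$ in $[-m/8,m/8]$ and $W_{d+1}<\dots<W_k$ in $[m,2m]$, with
lengths and mutual distances at least $cm$. Let
\[
Z=\prod_{i=1}^k\frac k{u|W_i|}\sum_{t\in W_i}
\#\{\text{visits of $\omega_i$ to }\gamma(t)\}.
\]
Each factor is a sum over $\omega_i$ with mean one, to which a path transversal to
$\gamma$ contributes at most $\lambda^Cm^{-1/2}\le m^{-1/3}$. By Lemmas \ref{L:hide}
and \ref{L:reg}, $Z\ge1-cm^{-1/12}$ outside an event of negligible probability. It
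thus suffices to show that
\begin{equation}\label{withZ}
\sum_\gamma\mu(\gamma)E[Z\,G(\tom+\gamma)]\le(|\mu|+m^{-1/24d})E[G(\tom)]+\e_T.
\end{equation}

Choose independent uniform times $t_i\in W_i$. We call them \emph{corners}, and we
call the pieces $\gamma[t_i,t_{i+1}]$, $i\in\Z/k\Z$, \emph{sides}. By Mecke's
formula and \eqref{palm}, the factor $Z$ amounts to adding two independent killed
walks $w_i^-,w_i^+$ from each $\gamma(t_i)$, joined into one path. We reconnect
them: let $w_i'$ follow $w_i^-$ backwards, then the $i$-th side, then $w_{i+1}^+$.
The paths $w_1',\dots,w_k'$ have the same total visit counts as $\gamma$ and the $k$
added paths. So the left side of \eqref{withZ} is that of \eqref{hide}, where
$\phi\,d\varrho^{\otimes k}$ is the distribution of $(w_i')_{i\le k}$ under $\mu$,
of mass $|\mu|$.

Let $S\subset\{1,\dots,k\}$ be non-empty. Freezing $(w_i)_{i\in S}$ and integrating
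the other variables of $\phi$ gives
\begin{equation}\label{phiS}
\phi_S=(k/u)^{|S|}\sum\widetilde\mu(s_i,\,i\in S)\prod_{i\in S}q^{-(|s_i|-1)}.
\end{equation}
The sum runs over all choices of a time interval in each $w_i$, with $s_i$ the
corresponding sub-path, and $\widetilde\mu$ is the distribution of the sides. As
$m'\le T$, replacing $q^{-1}$ by $2d$ only costs a constant. In particular
$\phi\le T^C$ on paths with at most $T^2$ sites. By Lemma \ref{L:reg}, we lose a
negligible mass by restricting $\phi$ to tuples of regular paths which are
transversal to each other, to $\pi$ and to $\pi'$. We claim that for such paths
\begin{equation}\label{count}
\phi_S\le\lambda^Cm^{-1/2}.
\end{equation}
Lemma \ref{L:hide} with $\delta=m^{-1/3}$ then gives \eqref{withZ}.

By \eqref{sigma}, $\mu(\gamma)$ is at most $c\lambda^dm^d(2d)^{-m'}$ times the
probability that $\gamma(V-m)=\pi(V)$ and $\gamma(V')=\pi'(V'-m)$, for independent
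uniform $V,V'\in[m/4,3m/4)$. Call the times $V-m$ and $V'$ \emph{roots}. They lie
inside two different sides, and are separated by $d$ corners in each direction. Each
of the $k+2$ \emph{marks} $t_1,\dots,t_k,V,V'$ takes a given value with probability
at most $c/m$. The sides in $S$ and the roots form a subset of the circle
$\Z/m'\Z$, whose components we call \emph{blocks}. A \emph{contact} is a corner
between two sides in $S$, or a root inside a side in $S$. All loops charged by $\mu$
lie in one box of radius $c\lambda^2\sqrt m$. Up to factors $\lambda^C$, the sum
\eqref{phiS} is at most $m^d$ times the product of the following terms.
\begin{itemize}
\item Each gap between blocks has length at least $cm$. Summing over the steps in it
gives a transition probability, hence a factor $m^{-d/2}$.
\item A contact is an intersection of two transversal paths in the box. There are
$m^{1/2}$ choices for the pair of times, and one mark is involved. The factor is
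$m^{-1/2}$.
\item At each end of a block other than an isolated root, there are $m$ choices for
the time on the regular path $w_i$, and one mark is involved. The factor is $1$.
\item For a block without a root, one must also choose its position on the circle.
The factor is $m$.
\end{itemize}
Indeed, these choices determine the sub-paths $s_i$ and all marks belonging to sides
in $S$, and the probabilities of the other marks sum to one.

Unless $S$ contains all sides, there are as many gaps as blocks. If the roots lie in
different blocks, their two gaps cancel $m^d$. Each contact then contributes
$m^{-1/2}$, and each rootless block contributes $m^{1-d/2}\le m^{-1/2}$. At least
one of these occurs, since $S\ne\emptyset$. If the roots lie in the same block and
there is a gap, this block has at least $d+2$ contacts, which gives
$m^{d/2-(d+2)/2}=m^{-1}$. If $S$ contains all sides, there are $2d+2$ contacts,
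which again gives $m^{-1}$. This proves \eqref{count}.
\end{proof}

Let $K$ be the power of two in $[T^{\eta\zeta/2d},2T^{\eta\zeta/2d})$. Then
$K^{1+d/2}\le m^{\zeta/2}$.

\begin{lemma}\label{L:chain}
$\beta(Km)\preceq cK\beta(\lambda^2m)$.
\end{lemma}

\begin{proof}
Let $X$ be a bridge with $Km$ steps, and let $V_i$, $i\in\Z/K\Z$, be independent and
uniform in $[m/4,3m/4)$. Set $\gamma_i(s)=X(im+s)$ for $V_{i-1}-m\le s\le V_i$.
Extend $\gamma_i$ to $[-m,m]$ by independent steps, and close it into a loop with
$m'$ steps by a bridge. A stretch of $2m$ steps of $X$ has bounded density with
respect to simple random walk, so we may assume that all $\gamma_i$ are regular.
After summing over $X(0)$, their distribution is then at most
\begin{equation}\label{chain}
p_{Km}(0)^{-1}\prod_{i\in\Z/K\Z}\sigma(\gamma_i)J(\gamma_i,\gamma_{i+1}).
\end{equation}
The loops cover $X$, so
$D_XF(\omega)\le\sum_{j<K}D_{\gamma_j}F(\omega+\gamma_0+\dots+\gamma_{j-1})$. After
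a cyclic relabeling, each term has the form $H(\omega+\gamma_i+\dots+\gamma_{K-1})$,
with $H=D_{\gamma_0}F$ and $1\le i\le K$. Fix $\gamma_0=\gamma_K$, let
$x=\gamma_0(0)$, and define the closed and open chain sums
\begin{align*}
\mathsf c_i&=\sum_{\gamma_1,\dots,\gamma_{K-1}}J(\gamma_0,\gamma_1)
\prod_{l=1}^{K-1}\sigma(\gamma_l)J(\gamma_l,\gamma_{l+1})\
\E[H(\omega+\gamma_i+\dots+\gamma_{K-1})],\\
\mathsf o_i&=\sum_{\gamma_i,\dots,\gamma_{K-1}}\
\prod_{l=i}^{K-1}\sigma(\gamma_l)J(\gamma_l,\gamma_{l+1})\
\E[H(\omega+\gamma_i+\dots+\gamma_{K-1})].
\end{align*}
We omit errors $\e_T\P[\Piv(x)]$. Apply Lemma \ref{L:loop} and \eqref{loc} to
$\gamma_i$, with $\pi=\gamma_{i-1}$ and $\pi'=\gamma_{i+1}$. The weights of
$\gamma_1,\dots,\gamma_{i-1}$ sum to one, so
\[
\mathsf c_i\le\mathsf c_{i+1}+m^{-\zeta-d/2}\,\mathsf o_{i+1}.
\]
For $\mathsf o_i$, first insert $1=\sum_\pi\sigma(\pi)J(\pi,\gamma_i)$. By
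regularity, $\mu=0$ unless $|\pi(0)-\pi'(0)|_\infty\le4\lambda\sqrt m$, and these
$\pi$ have $\sigma$-mass at most $c\lambda^dm^{d/2}$. Hence
\[
\mathsf o_i\le(1+c\lambda^dm^{-\zeta})\,\mathsf o_{i+1}.
\]
Now $\mathsf o_K=\E H$. Also $\mathsf c_K\le c(Km)^{-d/2}\E H$, because closing the
chain prescribes the endpoint of a walk with at least $Km/2$ steps. By the choice of
$K$, we get $\mathsf o_i\le2\E H$ and then $\mathsf c_i\le c(Km)^{-d/2}\E H$ for all
$i$. With \eqref{chain} and \eqref{heat}, this gives
$\beta(Km)\preceq cK\sum_{\gamma_0}\sigma(\gamma_0)\E[D_{\gamma_0}F]$. By
\eqref{sigma}, the last sum is at most $c\beta(m')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:A}]
Let $n_0$ be the power of two in $[4\lambda^3T,8\lambda^3T)$. By \eqref{heat}, the
law of a walk with $[\lambda T]$ sites, restricted to regular paths, is at most $c$
times that of the beginning of a bridge with $n_0$ steps. Since
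$P[N>\lambda T]=\e_T$, \eqref{russo} gives $\sU\preceq c\kappa\beta(n_0)$.

Set $n_{j+1}=\lambda^2n_j/K$ as long as $n_j/K\ge T^\eta$. For small $\varepsilon$
we have $n_1\le T$, and the sequence stops at an index $s$ bounded in terms of
$\eta$ and $d$, with $T^\eta\le n_s\le T^{2\eta}$. As $K^s=\lambda^{2s}n_0/n_s$,
Lemmas \ref{L:chain} and \ref{L:short} give
\[
\sU\preceq c\kappa K^s\beta(n_s)\preceq c\lambda^{2s+4}\,T^{2C\eta}\sA.
\]
Choose $\eta$ with $2C\eta\le1/100$, and then $\varepsilon$ small.
\end{proof}

\section{Pivotal boxes}\label{S:piv}

Fix a family in \eqref{fam}, and let $A$ be a local event which is increasing in
$\cO$. Then $f=1_A$ or $f=1-1_A$ is increasing in $\I^{u,\alpha}$, and
$\partial_v\P_{v,T}[A]$ equals $\sU$ or $\alpha\sA$. Propositions \ref{P:T} and
\ref{P:A} show that, for all four families,
\begin{equation}\label{diff}
\sU\preceq T^{1/40}\,\partial_v\P_{v,T}[A],\qquad
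|\partial_T\P_{v,T}[A]|\preceq T^{-1-1/40}\,\partial_v\P_{v,T}[A].
\end{equation}
Let $\delta_T=80\,T^{-1/40}$, so that $-\partial_T\delta_T=2T^{-1-1/40}$. If $A$
depends on $B_R$, $R\ge1$, then $\Pi\le(2R+2T^3+1)^d$. Integrating \eqref{diff}
along the curves $T'\mapsto(v\pm\delta_{T'},T')$, $T'\ge T$, we obtain
\begin{equation}\label{add}
\P_{v-\delta_T,T}[A]-R^d\e_T\le\P_v[A]\le\P_{v+\delta_T,T}[A]+R^d\e_T.
\end{equation}

To go beyond \eqref{add}, we need to bound $\Pi$ by $\sU$. Let $\cD\subset\Z^d$ be
deterministic, $0\le r<R$, and $A=\{B_r\lr S_R\text{ in }\cO\cup\cD\}$. For an
integer $b\ge1$, let $A_x^+$ and $A_x^-$ be the events that $A$ occurs when $B(x,b)$
is declared open, respectively closed. Write $\theta_n=\P[0\lr S_n\text{ in }\cO]$.

\begin{lemma}\label{L:piv}
Let $b'\ge2b+2$ be an integer and
$\Lambda=cT^2(b')^d\big(|B_{b+1}|/\theta_{b+1}\big)^{4d+2}$. Then
\begin{equation}\label{piv1}
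\sum_x\P[A_x^+\setminus A]\le\Lambda\,\sU.
\end{equation}
If $\cD=\emptyset$ and $R-r>2b'$, then, with $\chi=\P[B_b\nlr S_{b'}]$,
\begin{equation}\label{piv2}
\sum_x\P[A_x^+\setminus A_x^-]\le\chi^{-1}\Lambda\,\sU.
\end{equation}
\end{lemma}

\begin{proof}
We start with a standard two-point bound. Let $t=\theta_{b+1}/|B_{b+1}|$ and
$1\le n\le b+1$. By symmetry, some $z\in S_n$ with first coordinate $n$ is connected
to $0$ in $B_n$ with probability at least $t$. By reflection and the FKG inequality,
$0\lr2ne_1$ in $B_n\cup B(2ne_1,n)$ with probability at least $t^2$. Two neighbors
are both open with probability at least $t^2$. Changing one coordinate at a time, we
find that any $y,z\in B(x,b+1)$ are connected in $\cO\cap B(x,b')$ with probability
at least $t^{4d}$.

Let $\cF$ be generated by the paths which avoid $B(x,b')$, with their holding times,
and let $p=\P[A|\cF]$. The set $\cO\cap B(x,b')$ is independent of $\cF$, and the
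FKG inequality holds given $\cF$. For $y,z\in B(x,b+1)$, let $E_{y,z}$ be the
increasing event that $y$ belongs or is connected to $B_r$, and $z$ belongs or is
connected to $S_R$, in $\cO\cup\cD$. Considering the first and last visits of a
crossing to $B(x,b)$ shows that $A_x^+\subset A\cup\bigcup_{y,z}E_{y,z}$. Also
$E_{y,z}\cap\{y\lr z\}\subset A$, whence $p\ge t^{4d}\,\P[E_{y,z}|\cF]$. Thus
\[
\P[A_x^+|\cF]\le2t^{-4d-2}p,\qquad\text{and so}\qquad
\P[A_x^+\setminus A\,|\,\cF]\le2t^{-4d-2}\big(p\wedge(1-p)\big)
\le4t^{-4d-2}\,\mathrm{Var}(1_A|\cF).
\]
Apply \eqref{poinc} and sum over $x$. A path meets at most $T^2|B_{b'}|$ of the
boxes $B(x,b')$, and \eqref{piv1} follows.

In the second case, $B(x,b')$ does not meet both $B_r$ and $S_R$. If $A_x^-$ fails
and $B(x,b)\nlr S(x,b')$, then $A$ fails. Both conditions are decreasing, so
$1-p\ge\chi\,\P[(A_x^-)^c|\cF]$. Hence
$\P[A_x^+\setminus A_x^-|\cF]\le2\chi^{-1}t^{-4d-2}(p\wedge(1-p))$, and we conclude
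as before.
\end{proof}

\section{A finite-size criterion for percolation}\label{S:fs}

Let $C_1=8d^2+5d+3$, $C_2=C_1+3$ and $C_3=2C_2^2+dC_2+2$. For an integer $a$, we say
that $v$ is \emph{$a$-good} if
\[
\P_v\big[B_a\nlr S_{a^{C_2}}\big]\le a^{-C_3}.
\]
The merging argument below is that of Benjamini and Tassion \cite{BT}, which plays
the same role in \cite{DGRS,RI2}.

\begin{proposition}\label{P:fs}
If $a\ge c$ and $v$ is $a$-good, then $v+a^{-1/50}\ge v_*$.
\end{proposition}

\begin{proof}
Let $N=a^{C_2}$, $a'=N^2$, $N'=(a')^{C_2}$ and $v'=v+2\delta_a+1/a$. We show that
\begin{equation}\label{step}
\text{$v'$ is $a'$-good, \ and \
$\P_{v'}[B_r\lr S_{N'}]\ge\P_v[B_r\lr S_N]-2/a$ \ for $r\le a$.}
\end{equation}
Iterating this, with $r$ equal to the initial value of $a$, gives
$\P_{v+a^{-1/50}}[B_a\lr\infty]\ge1/2$, which proves the proposition.

Take $T=a$. Let $\cD$ be the union of the boxes $B(y,a+1)$ over a Bernoulli set of
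centers $y$ with density $s$, independent of $\omega$. Let $Q$ be the joint law of
$\cO$ under $\P_{v+\delta_a,a}$ and of $\cD$ with $s=s_0=a^{-C_1-1}$. By
\eqref{add}, $Q[B_a\nlr S_N\text{ in }\cO]\le2a^{-C_3}$.

We first remove $\cD$ by raising $v$. At all parameters above $v+\delta_a$ we have
$\theta_{a+2}\ge1/(2|B_a|)$. Let $A=\{B_r\lr S_{N'}\text{ in }\cO\cup\cD\}$, with
any $r<N'$. Apply \eqref{piv1}, with $b=a+1$ and $b'=2b+2$, and \eqref{diff} to each
realization of $\cD$. For $s\le s_0$, Russo's formula in $s$ gives
$\partial_s\P[A]\le a^{C_1}\partial_v\P[A]+\e_a$. We lower $s$ linearly to $0$ while
raising $v$ by $1/a$, and then use \eqref{add}. This yields
\begin{equation}\label{remove}
\P_{v'}[B_r\lr S_{N'}]\ge Q[B_r\lr S_{N'}\text{ in }\cO\cup\cD]-\e_a.
\end{equation}

Let $M=[N/10]$. Call \emph{arms} the components of $\cO\cap B(x,3M)$ which meet
$S(x,3M)$. Let $G_x$ be the event that
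\begin{itemize}
\item[i)] $B(y,a)\lr S(y,N)$ in $\cO$, for all $y\in B(x,2M)$, and
\item[ii)] all arms meeting $B(x,M)$ are connected in $(\cO\cup\cD)\cap B(x,3M)$.
\end{itemize}
We claim that ii) fails with negligible probability given any $\cO$ satisfying i).
Let $j_*=\lceil\log_2|B_{3M}|\rceil$ and $r_j=2M-j[M/j_*]$ for $0\le j\le j_*$. In
round $j$ we add the boxes of $\cD$ whose centers satisfy
$r_{j+1}<|y-x|_\infty\le r_j-a-1$. Before round $j$, divide the arms into classes
according to the connections made so far. Let $n_j$ be the number of classes
containing an arm which meets $B(x,r_j)$.

If the arms meeting $B(x,r_{j+1})$ lie in one class, then $n_{j+1}=1$. Otherwise,
fix one of their classes. Each sphere of centers used in round $j$ meets an arm in
this class and an arm outside it. The sphere is connected, and by i) each of its
points is within distance $a$ of an arm. So it contains a point $y$ such that
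$B(y,a+1)$ meets an arm in the class and an arm outside it, and both arms meet
$B(x,r_j)$. There are at least $M/2j_*$ spheres. The class therefore merges with
another class counted by $n_j$, except with probability $(1-s_0)^{M/2j_*}=\e_a$. By
a union bound, $n_{j+1}\le1\vee(n_j/2)$ for all $j<j_*$, outside an event of
negligible probability. Then $n_{j_*}=1$, which proves the claim. Consequently,
\[
Q[G_{x+ie_1}\text{ holds for all }0\le i\le2N']\ge1-cN'N^da^{-C_3}\ge1-1/a.
\]
On this event, the paths provided by i) around consecutive points are connected by
ii). Thus $B(x,a)$ is connected to $B(x+2N'e_1,a)$ in $\cO\cup\cD$, and so is every
path in $\cO$ from $B(x,a)$ to $S(x,N)$. With $x=0$, \eqref{remove} and \eqref{add}
give the second part of \eqref{step}. For $x=5jNe_2$, $0\le j<N/10$, these events
are independent and $B(x,a)\subset B_{a'}$. By \eqref{remove},
$\P_{v'}[B_{a'}\nlr S_{N'}]\le a^{-N/10}+\e_a\le(a')^{-C_3}$.
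\end{proof}

\section{Equality of the critical parameters}\label{S:end}

\begin{theorem}\label{T}
Let $d\ge3$. For each family in \eqref{fam} and every $v<v_*$, the bound
\eqref{decay} holds. In particular, $\alpha_*(u)=\alpha_{**}(u)$ for all $u\ge0$,
and $u_*(\alpha)=u_{**}(\alpha)$ for all $\alpha\ge0$.
\end{theorem}

\begin{proof}
The equalities follow from \eqref{decay} for the third and second families, the case
$u=0$ being trivial. Write $\theta_R(v)$ and $\theta_R(v,T)$ for the probability of
$\{0\lr S_R\}$ under $\P_v$ and $\P_{v,T}$. Fix $v<v_0<v_1<v_*$. The main step is to
show that
\begin{equation}\label{claim}
\theta_R(v_0)\le R^{-2d}\quad\text{for infinitely many }R.
\end{equation}

Assume that \eqref{claim} fails. By Proposition \ref{P:fs}, $v_1$ is not $a$-good
for any large $a$. Let $I\subset(v_0,v_1)$ be a compact interval with non-empty
interior. For large $T$, set $b=\lceil T^3\rceil$ and $b'=b^{C_2}$. By \eqref{add}
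and monotonicity, for all $v'\in I$,
\[
\theta_{b+1}(v',T)\ge cb^{-2d},\qquad\P_{v',T}[B_b\nlr S_{b'}]\ge cb^{-C_3}.
\]
For $A=\{0\lr S_R\}$ with $R>2b'$, \eqref{piv2} now gives $\Pi\le T^C\sU$. The error
terms in \eqref{diff} can therefore be absorbed, and on $I$,
\begin{equation}\label{exact}
\sU\le2T^{1/40}\,\partial_v\theta_R,\qquad
|\partial_T\theta_R|\le2T^{-1-1/40}\,\partial_v\theta_R.
\end{equation}
Fix $T$ large, with $8\delta_T<|I|$. Integrate \eqref{exact} along the curves
$(v'\pm\delta_{T'},T')$ up to $T'=R^{1/4C_2}$, and use \eqref{add} at that point.
For large $R$ and $v'\pm\delta_T\in I$, we obtain
\begin{equation}\label{sandwich}
\theta_R(v'-\delta_T,T)-\e_R\le\theta_R(v')\le\theta_R(v'+\delta_T,T)+\e_R.
\end{equation}

For this fixed $T$, on which constants may now depend, we follow \cite{DRT}. The
OSSS inequality \cite{OSSS} (see \cite{DRT2} for general product spaces) applies to
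a $\{0,1\}$-valued function of independent variables and an algorithm computing it.
It bounds the variance by the sum, over the variables, of the probability of being
queried times the probability that resampling changes the function. We take as
variables the collections $\omega_x$ of paths starting at $x$, with their holding
times. By \eqref{poinc}, the resampling probabilities sum to at most $2\sU$. For
$1\le k\le R$, exploring the clusters of $S_k$ in $B_R$ determines $\{0\lr S_R\}$.
This queries $\omega_x$ only if $B(x,T^2+1)$ meets or is connected to $S_k$.
Averaged over $k$, the probability of this is at most $cR^{-1}\sum_{j<R}\theta_j$.
Since $1-\theta_R\ge\P[0\notin\cO]\ge c$, the first bound in \eqref{exact} gives
\[
\partial_v\theta_R(\cdot,T)\ge c\,\frac R{\sum_{j<R}\theta_j(\cdot,T)}\,
\theta_R(\cdot,T)\quad\text{on $I$, for }R>2b'.
\]
Lemma 3.1 of \cite{DRT} concerns a bounded, convergent sequence of non-negative,
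increasing, differentiable functions on a compact interval, with
$f_n'\ge nf_n/\sum_{j<n}f_j$. It provides a threshold below which $f_n$ decays
exponentially and above which $\lim f_n>0$. We apply it to a multiple of
$\theta_{2b'+n}(\cdot,T)$. Let $\bar v$ be the midpoint of $I$. If the threshold
exceeds $\bar v$, then \eqref{sandwich} gives $\theta_R(\bar v-\delta_T)\le\e_R$,
contrary to our assumption. Otherwise \eqref{sandwich} gives
$\lim_R\theta_R(\bar v+2\delta_T)>0$, contrary to $v_1<v_*$. This proves
\eqref{claim}.

It remains to renormalize. Let $\mathsf p(R,v')=\P_{v'}[B_R\lr S_{2R}]$, which is at
most $|B_R|\theta_R(v')$. A path from $B_{100R}$ to $S_{200R}$ connects $B(x,R)$ to
$S(x,2R)$ for some $x\in R\Z^d\cap S_{120R}$, and also for some
$x\in R\Z^d\cap S_{180R}$. For $T=\sqrt R$, two such events are independent in the
finite-range model. Using \eqref{add} twice,
\[
\mathsf p(100R,\,v'-2\delta_{\sqrt R})\le C\,\mathsf p(R,v')^2+\e_R.
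\]
Let $R_n=100^nR_0$, with $R_0$ as in \eqref{claim} and so large that
$\sum_n2\delta_{\sqrt{R_n}}\le v_0-v$. Set
$y_n=C\,\mathsf p\big(R_n,\,v_0-\sum_{j<n}2\delta_{\sqrt{R_j}}\big)$. Then
$y_0\le1/(2e)$ and $y_{n+1}\le y_n^2+\e_{R_n}$. For large $R_0$, induction gives
$y_n\le\frac12\exp(-\vartheta^n)$, with $\vartheta=\vartheta(d)\in(1,2]$. This is
\eqref{decay} along the sequence $R_n$. For general $R$, take $n$ with
$10R_n\le R<10R_{n+1}$, and cover $S_R$ by a bounded number of boxes of radius
$R_n$.
\end{proof}

\begin{remark}
1) For the first two families in \eqref{fam}, and in particular for the vacant set
$\V^{u,0}$, the proof does not use Section \ref{S:A}.

\smallskip\noindent
2) Theorem \ref{T} concerns the subcritical phase. We do not prove local uniqueness
in the supercritical phase, nor do we identify the optimal rate in \eqref{decay}.
For $\V^{u,0}$, see \cite{RI1} and \cite{PT} on these questions. \hfill$\square$
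\end{remark}

\end{document}
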